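\documentclass[11pt]{article}
\usepackage[a4paper,margin=25mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[pdfusetitle,colorlinks=true,urlcolor=blue,citecolor=blue,linkcolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}

\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\G}{\mathbb G}
\newcommand{\cO}{\mathcal O}
\newcommand{\cM}{\mathcal M}
\newcommand{\cA}{\mathcal A}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fu}{\mathfrak u}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fP}{\mathfrak P}
\newcommand{\Nm}{\mathrm N}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\ord}{ord}

\title{A uniform analytic subgroup theorem modulo primes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
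\maketitle

\begin{abstract}
The inequality behind the exclusion of Landau--Siegel zeros is extended to every commutative algebraic group, uniformly in the number field and with the best possible constant. It yields an analogue modulo primes of W\"ustholz's analytic subgroup theorem.
\end{abstract}

\section{Introduction}

OpenAI~\cite{OpenAI} and Kerr~\cite{Kerr} exclude Landau--Siegel zeros by showing that $(\sqrt q)^p\equiv-\sqrt q$ cannot hold for nearly all primes $p$ up to a large power of $|q|$. Congruences of this kind are now covered by the recent proofs of the Riemann hypothesis for Dirichlet and Artin $L$-functions, see~\cite{BanksRH,Liu}. They are the toric case of a question about any algebraic group: how often can the $p$-th power of a given invariant derivation lie in a given subspace? Once the group has an abelian part, Artin $L$-functions no longer govern this question. We give a sharp uniform bound for all commutative groups.

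Let $G$ be a connected commutative algebraic group of dimension $n\ge1$ over a number field $K_0\subset\C$. Write $\fg$ for its Lie algebra, $G_u$ for its largest unipotent subgroup and $\fu=\Lie G_u$. Put $\rho=1$ if $G$ is linear and $\rho=2$ otherwise. For a subspace $W\subseteq\fg_\C$ define
\[
 \theta(W)=\max_{H}\frac{\dim(W\cap\Lie H)}{\dim H},
\]
where $H$ runs over the nonzero connected algebraic subgroups of $G_\C$. Thus $\theta(W)\le1-1/n$ unless $W$ contains the Lie algebra of such a subgroup.

Fix a basis $\partial_1,\dots,\partial_n$ of $\fg$, an integer $\Delta\ge1$, and a smooth group scheme over $\cO_{K_0}[1/\Delta]$ extending $G$ whose Lie algebra has this basis. Let $K\supseteq K_0$ be a number field. We call $x\in\fg_K$ \emph{integral} if its coordinates lie in $\cO_K$, and write $\|x\|$ for the largest absolute value of their conjugates. If $\fp\nmid\Delta$ is a prime of $K$ above $p$, then the $p$-th power of the derivation $x\bmod\fp$ is again an invariant derivation $x^{[p]}$. This operation is additive and $(cx)^{[p]}=c^px^{[p]}$. For lists $x=(x_1,\dots,x_u)$ and $w=(w_1,\dots,w_m)$ of integral vectors put
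\[
 \kappa_\fp(x;w)=\dim\Bigl\{c\in(\cO_K/\fp)^u:\ \Bigl(\sum_ic_ix_i\Bigr)^{[p]}\in\sum_j(\cO_K/\fp)\,w_j\Bigr\}.
\]
We average a function $\kappa_\fp$, or the indicator function of a set of primes, by
\[
 \cM_K(\kappa;X)=\frac1{[K:\Q]}\sum_{\substack{p\le X\\p\nmid\Delta}}\ \sum_{\fp\mid p}\kappa_\fp\frac{\log\Nm\fp}{p}.
\]
By Mertens' estimate, $\cM_K(1;X)\le\log X+O(1)$ for every $K$, and $\cM_K(1;X)\sim\log X$ for fixed $K$.

\begin{theorem}\label{thm:main}
For each $\varepsilon>0$ there is a constant $C$, depending only on $\varepsilon$ and on $G$ with its chosen model and basis, with the following property. Let $K\supseteq K_0$ be any number field and $B\ge2$. Let $x_1,\dots,x_u,w_1,\dots,w_m\in\fg_K$ be integral with $\|x_i\|,\|w_j\|\le B$. Suppose that the $x_i$ are linearly independent modulo $\fu$ and that the $w_j$ form a basis of $W$. Then for all $X\ge2$,
\begin{equation}\label{eq:main}
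 \cM_K\bigl(\kappa(x;w);X\bigr)\le u\Bigl(1-\frac{1-\theta(W)}{\rho}\Bigr)\log X+\varepsilon\log X+C\log B.
\end{equation}
The factor $1-(1-\theta)/\rho$ cannot be lowered for either value of $\rho$ or any rational $\theta\in[0,1]$.
\end{theorem}

For $G=\G_m^2$, $x=(1,\sqrt q)$ and $w=(1,-\sqrt q)$ we have $\theta(W)=1/2$, and~\eqref{eq:main} reads
\[
 \sum_{\substack{p\le X\\(q/p)=-1}}\frac{\log p}{p}\le\Bigl(\frac12+\varepsilon\Bigr)\log X+O_\varepsilon(\log|q|).
\]
Together with~\cite[Lemma~1]{Kerr}, this recovers the theorem of~\cite{OpenAI,Kerr}. For a general group we obtain the following dichotomy.

\begin{theorem}\label{thm:subgroup}
Let $x\in\fg_K$, let $W\subseteq\fg_K$ be a subspace, and let $H$ be the largest connected algebraic subgroup with $\Lie H\subseteq W$. Let $\mathcal S$ be the set of primes $\fp$ of $K$ at which $x^{[p]}$ lies outside the reduction of $W$. If $x\in\Lie H+\fu$, then $\mathcal S$ is finite. Otherwise
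\[
 \liminf_{X\to\infty}\frac{\cM_K(\mathcal S;X)}{\log X}\ge\frac1{\rho\dim(G/H)}.
\]
\end{theorem}

W\"ustholz's theorem~\cite{Wustholz} has the same shape, with a logarithm of an algebraic point in place of the sequence $(x^{[p]})$. It determines all linear relations among abelian periods, see~\cite{HW}. Theorem~\ref{thm:subgroup} does the same for Frobenius matrices, whose entries are finite periods in the spirit of Rosen~\cite{Rosen}.

To state this, let $A$ be an abelian variety of dimension $g$ over $K$, and let $A^\natural$ be its universal vector extension~\cite{MM}. At almost every prime $\fp$ of degree one, the $p$-th power map of $A^\natural$ factors through a linear map
\[
 F_\fp:\Lie A\bmod\fp\longrightarrow\Lie A^\natural\bmod\fp.
\]
Here $\Lie A=H^1(A^\vee,\cO)$ and $\Lie A^\natural=H^1_{\mathrm{dR}}(A^\vee)$. Projecting $F_\fp$ back to $\Lie A$ gives the Hasse--Witt matrix of $A^\vee$, see~\cite[\S15]{Mumford}.

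\begin{theorem}\label{thm:frobenius}
Let $\varphi$ be a $K$-linear form on $\Hom_K(\Lie A,\Lie A^\natural)$. If $\varphi$ vanishes on every map commuting with $\End_K(A)$, then $\varphi(F_\fp)=0$ for almost all $\fp$ of degree one. Otherwise $\varphi(F_\fp)\ne0$ on a set of primes of lower Dirichlet density at least $1/(2g^2+2)$.
\end{theorem}

The closest earlier result is the theorem of Bost~\cite{Bost}, which builds on work of the Chudnovskys~\cite{CC} and Andr\'e~\cite{Andre}. It says that a Lie subalgebra stable under $p$-th powers at almost all primes is algebraic. Tang~\cite{Tang} uses a version for sets of primes of density one. These results need the whole subspace to be stable, whereas Theorem~\ref{thm:subgroup} concerns one vector, which need not lie in $W$. Applying it to a basis of $W$ gives Bost's theorem for commutative groups. Banks~\cite{BanksBase} extends the Landau--Siegel argument in another direction, to a general base field.

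Our method has two limits. It gives nothing new about zeros of $L$-functions. It also stops at linear relations, so it does not prove Serre's conjecture that the Hasse--Witt determinant is nonzero infinitely often.

\paragraph{Acknowledgement} The interpolation determinant comes from~\cite{OpenAI}. The unequal weights, the triangular change of basis in Lemma~\ref{divisibility} and the use of an auxiliary field follow~\cite{OpenAI,Kerr}. Lemma~\ref{interpolation} is an interpolation estimate of the type due to Masser~\cite{Masser} and Fischler~\cite{Fischler}. We prove it here because its constant must be independent of the subspace.

\paragraph{Analytic input}
We quote two standard results. The first is due to Serre~\cite{Serre}. For linear groups any affine embedding has the stated property, since the $\Theta_i$ are then exponential polynomials.

\begin{lemma}\label{serre}
There is an embedding $G\subset\mathbb P^\nu$ over $K_0$, sending $0$ to $(1:0:\dots:0)$, such that for every embedding $K_0\to\C$ the exponential map is given by entire functions $\Theta=(\Theta_0,\dots,\Theta_\nu)$ with
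\[
 \Theta_0(0)=1,\qquad \log|\Theta_i(z)|\le O(1+|z|^\rho).
\]
\end{lemma}

The second is Philippon's zero estimate~\cite[Th\'eor\`eme 2.1]{Philippon} at a single point. It holds for any projective embedding of $G$.

\begin{lemma}\label{philippon}
There is a constant $c_1\ge1$, depending only on the embedded group $G$, with the following property. Let $V\subseteq\fg_\C$ be a subspace and let $N,T\ge1$ be integers. Suppose that a form $P$ of degree $N$ is not identically zero on $G$, and that $P(\Theta(z))|_V$ vanishes to order greater than $nT$ at $0$. Then some connected algebraic subgroup $H\ne G$ satisfies
\[
 T^{\dim V-\dim(V\cap\Lie H)}\le c_1N^{\dim(G/H)}.
\]
\end{lemma}

\paragraph{Algebraic groups}
We write $\fh=\Lie H$. The quotient $G/G_u$ is semiabelian. The Lie algebra of any connected subgroup of a complex semiabelian variety is spanned by the periods of that subgroup, so there are only countably many such subgroups. Every subspace of $\fu$ is the Lie algebra of a subgroup, and the $p$-th power map kills $\fu$ at almost all primes.

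Lemma~\ref{philippon} is sharp when $\theta(V)=\dim V/n$. We can always reach this case by enlarging both $G$ and $V$.

\begin{lemma}\label{enlarge}
Let $0<\theta<1$ be rational. There is an integer $l$, depending only on $n$ and $\theta$, such that for $G'=G\times\G_m^l$ every $V\subseteq\fg_\C$ with $\theta(V)\le\theta$ lies in a subspace $V'\subset\Lie G'_\C$ with
\[
 \dim V'=\theta\dim G',\qquad\theta(V')\le\theta.
\]
\end{lemma}

\begin{proof}
Put $\fg'=\Lie G'_\C$ and $n'=n+l$. Choose $l$ so that $\theta n'$ is an integer and
\begin{equation}\label{eq:l}
 \theta\bigl((1-\theta)n'-n\bigr)\ge2n.
\end{equation}
For a connected subgroup $H\subseteq G'$, put $H^+=H+G_u$ and let $H^-$ be the intersection of the kernels of all homomorphisms $H^+\to\G_a$. Both depend only on the image of $H$ in $G'/G_u$, so they range over a countable set. Since $H^+/H$ is a vector group, $H^-\subseteq H\subseteq H^+$. The group $H^+/(H^-+G_u)$ is both unipotent and semiabelian, hence trivial. Therefore $\dim H^+-\dim H^-\le n$.

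Take $V'\supseteq V$ of dimension $\theta n'$ such that $V'/V$ is in general position with respect to each of the countably many spaces $(\fh^\pm+V)/V$. Then for each $H$ and each sign, either $V'\cap\fh^\pm\subseteq V$ or $V'+\fh^\pm=\fg'$.

If $V'\cap\fh^+\subseteq V$, then $V'\cap\fh=V\cap\Lie(H\cap G)$ has dimension at most $\theta\dim H$. If $V'+\fh^-=\fg'$, then
\[
 \dim(V'\cap\fh)=\dim H-(1-\theta)n'\le\theta\dim H.
\]
In the remaining case $V'\cap\fh^-\subseteq V$ and $V'+\fh^+=\fg'$. The first gives $\dim(V'\cap\fh)\le2n$, and the second gives $\dim H\ge(1-\theta)n'-n$. Now use~\eqref{eq:l}.
\end{proof}

\paragraph{Polynomials}
The next lemma will supply a nonzero determinant.

\begin{lemma}\label{interpolation}
Let $0<\theta<1$ be rational. There is a constant $c=c(G,\theta)$ such that, whenever $\theta(V)\le\theta$, $D\ge1$ and $N\ge cD^\theta$, every polynomial of degree at most $D$ on $V$ is the Taylor polynomial of degree $D$ at $0$ of $P(\Theta(z))|_V$ for some form $P$ of degree $N$.
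\end{lemma}

\begin{proof}
Embed the group $G'$ of Lemma~\ref{enlarge} by the Segre map. Forms on $G'$ restrict to forms of the same degree on $G$, so it suffices to treat $(G',V')$. We may therefore assume that $d=\dim V$ equals $\theta n$. Implied constants in this proof depend only on $G$ and $\theta$.

Every connected $H$ now satisfies $d-\dim(V\cap\fh)\ge\theta\dim(G/H)$. Let $N_0\ge1$ be an integer and put $T_0=N_0^{1/\theta}$. By Lemma~\ref{philippon}, if $P$ has degree $N_0$ and is nonzero on $G$, then $f=P(\Theta)|_V$ vanishes to order $O(T_0)$ at $0$.

Choose coordinates on $V$. Order exponents first by total degree and then lexicographically, and call the least exponent occurring in $f$ its leading exponent. The number of leading exponents equals the dimension of the space of all such $f$, which is at least
\[
 \binom{N_0+n}{n}\ge\frac{T_0^d}{n!}.
\]
All of them have entries $O(T_0)$, so only $O(DT_0^{d-1})$ have an entry less than $D$. Hence for some $N_0\ll D^\theta$ there is a form $P$ of degree $N_0$ whose leading exponent $a$ satisfies $a_i\ge D$ for all $i$.

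We lower this exponent by differentiating. Near $(0,0)$, addition on $G$ is given by a tuple $\Phi(Z;Z')$ of bihomogeneous forms of some degree $c_2$ in $Z$. Thus
\[
 \Phi(\Theta(z);\Theta(t))=h(z,t)\,\Theta(z+t),
\]
where $h$ is holomorphic near $(0,0)$ and $h(0,0)\ne0$. For an exponent $b$ with $b\le a$ in each entry, put
\[
 P_b(Z)=\partial_t^bP\bigl(\Phi(Z;\Theta(t))\bigr)\big|_{t=0},\qquad t\in V.
\]
This is a form of degree $c_2N_0$. Leibniz' rule gives, for $z\in V$ near $0$,
\[
 P_b(\Theta(z))=h(z,0)^{N_0}\,\partial^bf(z)+\sum_{b'\le b,\ b'\ne b}h_{b'}(z)\,\partial^{b'}f(z)
\]
with $h_{b'}$ holomorphic. Since $\partial^{b'}f$ has leading exponent $a-b'$, the left side has leading exponent $a-b$. So every exponent of total degree at most $D$ is the leading exponent of a form of degree $c_2N_0$. The claim for $N=c_2N_0$ follows by triangularity. For larger $N$, multiply by a power of a linear form that is nonzero at the identity.
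\end{proof}

\paragraph{Vanishing modulo primes}
Replacing $\Delta$ by a multiple changes the left side of~\eqref{eq:main} by $O(1)$, uniformly in $K$. Let $Z_0,\dots,Z_\nu$ be the coordinates in Lemma~\ref{serre}. Choose an affine neighbourhood of $0$ on which $Z_0\ne0$, and generators $\xi_1,\dots,\xi_s$ of its coordinate ring that vanish at $0$ and include $Z_1/Z_0,\dots,Z_\nu/Z_0$. We may then assume that the $\xi_j$ are regular along the zero section of the model, and that each $\Delta\partial_i$ preserves $\cO_{K_0}[\xi_1,\dots,\xi_s]$.

Let $x_1,\dots,x_u,y_1,\dots,y_m\in\fg_K$ be linearly independent and integral, with $u\ge1$ and $\|x_i\|,\|y_j\|\le B$. Let $V$ be their span. Until the end of Lemma~\ref{nested} we write $\kappa_\fp=\kappa_\fp(x;(x,y))$, so the target space $V$ contains the $x_i$. For integers $M,D\ge2$ put
\[
 \cA=\{(a,b)\in\Z_{\ge0}^u\times\Z_{\ge0}^m:\ |a|+M|b|\le D\},\qquad r=\#\cA,\qquad E=\sum_{(a,b)\in\cA}a_1.
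\]
Given monomials $P_1,\dots,P_r$ of degree $N$ in $Z_0,\dots,Z_\nu$, set $f_j=P_j/Z_0^N$. Regarding $x^ay^b$ as a product of commuting derivations, define
\[
 \Lambda=\det\bigl((x^ay^bf_j)(0)\bigr)_{(a,b)\in\cA,\ 1\le j\le r}\in K.
\]

\begin{lemma}\label{divisibility}
We have $\Delta^{rD}\Lambda\in\cO_K$. If $\fp\nmid\Delta$ lies above $p>M$, then
\[
 \ord_\fp\Lambda\ge\kappa_\fp\Bigl(\frac Ep-r\Bigr).
\]
\end{lemma}

\begin{proof}
The function $\Delta^Dx^ay^bf_j$ lies in $\cO_K[\xi_1,\dots,\xi_s]$, so its value at $0$ lies in $\cO_K$. This gives the first assertion.

Let $\cO_\fp$ be the localisation of $\cO_K$ at $\fp$. Changing the $x_i$ by a matrix in $\mathrm{GL}_u(\cO_\fp)$ acts invertibly on each block of rows with given $|a|$ and $b$, so it multiplies $\Lambda$ by a unit. We may therefore assume that
\[
 x_i^{[p]}\equiv t_i\pmod\fp\qquad(1\le i\le\kappa_\fp),
\]
where each $t_i$ is an $\cO_\fp$-linear combination of the entries of $x$ and $y$. Let $\mathcal R$ be the local ring of the model over $\cO_\fp$ at the identity of its special fibre. It contains the $f_j$ and is preserved by our derivations. The $\cO_\fp$-linear operator $x_i^p-t_i$ maps $\mathcal R$ into $\fp\mathcal R$.

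Write $a_i=pe_i+v_i$ with $0\le v_i<p$, and replace the operator $x^ay^b$ by
\[
 \prod_{i\le\kappa_\fp}(x_i^p-t_i)^{e_i}x_i^{v_i}\cdot\prod_{i>\kappa_\fp}x_i^{a_i}\cdot y^b.
\]
As $p>M$, this differs from $x^ay^b$ by monomials of smaller weight $|a|+M|b|$. The replacement is thus a unitriangular row operation and leaves $\Lambda$ unchanged. The new row is divisible by $\fp^{e}$ with $e=\sum_{i\le\kappa_\fp}\lfloor a_i/p\rfloor$. Summing over $\cA$, which is symmetric in the $a_i$, gives the result.
\end{proof}

\paragraph{Size of the determinant}
Implied constants below may depend on $G$ and $M$, but not on $K$ or the vectors.

\begin{lemma}\label{size}
For every embedding $\sigma:K\to\C$ and every $R\ge1$,
\[
 \log|\sigma\Lambda|\le\sum_{(a,b)\in\cA}(|a|+|b|)\log\frac DR+O\bigl(rNR^\rho+rD\log B\bigr).
\]
\end{lemma}

\begin{proof}
Let $\Theta$ be attached to $\sigma|_{K_0}$ by Lemma~\ref{serre}. Since $\Theta_0(0)=1$ and $\cA$ is stable under lowering exponents, multiplying every $\sigma(f_j)\circ\exp$ by $\Theta_0^N$ is a unitriangular row operation. Hence $\sigma\Lambda$ is the determinant of the derivatives of orders $(a,b)\in\cA$ at $0$ of the entire functions
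\[
 z\longmapsto P_j\Bigl(\Theta\Bigl(\sum_iz_i\,\sigma x_i+\sum_iz_{u+i}\,\sigma y_i\Bigr)\Bigr).
\]
On the polydisc of radius $R/B$ these are at most $e^{O(NR^\rho)}$ in absolute value. By Cauchy's inequality and $a!\,b!\le D^{|a|+|b|}$, the entries of row $(a,b)$ are at most
\[
 (BD/R)^{|a|+|b|}e^{O(NR^\rho)}.
\]
Expand the determinant, and use $|a|+|b|\le D$ and $\log r!\ll rD$.
\end{proof}

Comparing these two lemmas proves~\eqref{eq:main} when the target space contains the $x_i$.

\begin{lemma}\label{nested}
For every $\varepsilon>0$ and $X\ge2$,
\[
 \cM_K(\kappa;X)\le u\Bigl(1-\frac{1-\theta(V)}\rho\Bigr)\log X+\varepsilon\log X+O_{G,\varepsilon}(\log B).
\]
\end{lemma}

\begin{proof}
This is trivial if $\theta(V)=1$, so suppose that $\theta(V)\le1-1/n$. Fix $M>n$ and put
\[
 \theta=\frac{\lfloor M\theta(V)\rfloor+1}{M},\qquad D=\lceil X\rceil,\qquad N=\lceil c(G,\theta)D^\theta\rceil,\qquad R=D^{(1-\theta)/\rho}.
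\]
Then $\theta$ takes one of finitely many values in $(0,1)$, and $NR^\rho\ll D$. By Lemma~\ref{interpolation}, the functionals $P\mapsto(x^ay^b(P/Z_0^N))(0)$ with $(a,b)\in\cA$ are linearly independent on forms of degree $N$. We can therefore choose the monomials $P_j$ so that $\Lambda\ne0$.

The centroid of a simplex gives $E\sim rD/(u+m+1)$ as $D\to\infty$. Since the lemma is trivial for bounded $X$, we may assume that $rD\le(n+2)E$. Then
\[
 \sum_{(a,b)\in\cA}(|a|+|b|)\le uE+\frac{rD}M\le\Bigl(u+\frac{n+2}M\Bigr)E.
\]
Estimating the norm of the nonzero integer $\Delta^{rD}\Lambda$ by Lemmas~\ref{divisibility} and~\ref{size}, we get
\[
 \frac1{[K:\Q]}\sum_{\substack{M<p\le X\\p\nmid\Delta}}\sum_{\fp\mid p}\kappa_\fp\Bigl(\frac Ep-r\Bigr)\log\Nm\fp
 \le\Bigl(u+\frac{n+2}M\Bigr)\Bigl(1-\frac{1-\theta}\rho\Bigr)E\log D+O(E\log B).
\]
We have $\sum_{\fp\mid p}\log\Nm\fp\le[K:\Q]\log p$. By Chebyshev's estimate, the terms involving $r$ contribute $O(rD)=O(E)$. Divide by $E$ and restore the primes $p\le M$ at a cost of $O(1)$. Since $\theta\le\theta(V)+1/M$, the lemma follows on taking $M$ large in terms of $n$ and $\varepsilon$.
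\end{proof}

\paragraph{Number fields}
To apply Lemma~\ref{nested} we must adjoin the $x_i$ to $W$, and doing so directly may raise $\theta$ to $1$. An auxiliary field avoids this loss.

Let $\ell\ge3$ and $k=\ell^2$. Fix a monic integer polynomial of degree $k$ with Galois group $S_k$, roots $\alpha_1,\dots,\alpha_k$ and splitting field $L$. The vectors
\[
 v_j=(1,\alpha_j,\dots,\alpha_j^{k-1}),\qquad1\le j\le k,
\]
form a basis of $\C^k$. Identify $\Lie G^k_\C$ with $\fg_\C\otimes\C^k$.

\begin{lemma}\label{twist}
Let $U,W\subseteq\fg_\C$ be subspaces meeting $\fu_\C$ trivially, and put
\[
 V=(U\otimes v_1)\oplus\bigoplus_{j>\ell+1}(W\otimes v_j).
\]
Then $\theta(V)\le\theta(W)+2n^2/\ell$.
\end{lemma}

\begin{proof}
Let $H\subseteq G^k$ be connected and nonzero. The successive quotients of the filtration $H\cap G^j$, $0\le j\le k$, are subgroups of $G$. Applying the definition of $\theta(W)$ to each gives $\dim(W^k\cap\fh)\le\theta(W)\dim H$. Hence
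\[
 \dim(V\cap\fh)\le\theta(W)\dim H+n.
\]
This is enough when $\dim H\ge\ell/(2n)$. For smaller $H$ we show that $V\cap\fh=0$.

Put $\mathfrak s=\fg_\C/\fu_\C$. The period lattice $\Omega\subset\mathfrak s$ of $G/G_u$ has rank at most $2n$. The image of $\fh$ in $\mathfrak s\otimes\C^k$ is spanned by at most $\dim H$ elements of $\Omega\otimes\Z^k$. Expanding these in a basis of $\Omega$ shows that the image lies in $\mathfrak s\otimes Y$, where $Y\subseteq\C^k$ is spanned by rational vectors and $\dim Y\le2n\dim H\le\ell$.

Let $\lambda_1,\dots,\lambda_k$ be the basis dual to the $v_j$. Some $\dim Y$ of these forms are independent on $Y$. The Galois group preserves $Y$ and induces every permutation of the $\lambda_j$, so any $\dim Y$ of them are independent on $Y$. In particular $(\lambda_2,\dots,\lambda_{\ell+1})$ is injective on $Y$. But the maps $1\otimes\lambda_j$ with $2\le j\le\ell+1$ vanish on $V$. Thus $V\cap\fh$ has zero image in $\mathfrak s\otimes\C^k$, so it lies in $V\cap\fu_\C^k=0$.
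\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We may assume that $u\ge1$ and $\theta(W)<1$, so that $W\cap\fu_\C=0$. Let $U$ be the span of the $x_i$ and put $K'=KL$. Apply Lemma~\ref{nested} to $G^k$ over $K'$, with the vectors $x_i\otimes v_1$ in the role of $x$ and the vectors $w_i\otimes v_j$, $j>\ell+1$, in the role of $y$. Write $\kappa'_\fP$ for the resulting function. By Lemma~\ref{twist},
\begin{equation}\label{eq:twisted}
 \cM_{K'}(\kappa';X)\le u\Bigl(1-\frac{1-\theta(W)}\rho\Bigr)\log X+\Bigl(\frac{2n^3}\ell+\frac\varepsilon2\Bigr)\log X+O_{G,\ell,\varepsilon}(\log B).
\end{equation}

Discard the finitely many $p$ dividing $\Delta$ or the discriminant of $\alpha_1$. For a remaining prime $\fP$ of $K'$ above $\fp$, there is a unique $j=j(\fP)$ with $\alpha_1^p\equiv\alpha_j\pmod\fP$. For any vector $z$ modulo $\fP$,
\[
 (z\otimes v_1)^{[p]}=z^{[p]}\otimes v_j.
\]
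Hence $\kappa'_\fP\ge\kappa_\fp(x;w)$ whenever $j(\fP)>\ell+1$. Let $\mathcal E$ be the set of $\fP$ with $j(\fP)\le\ell+1$. The remaining primes are unramified in $K'/K$, so
\begin{equation}\label{eq:descent}
 \cM_K\bigl(\kappa(x;w);X\bigr)\le\cM_{K'}(\kappa';X)+u\,\cM_{K'}(\mathcal E;X)+O_{n,\ell}(1).
\end{equation}

Membership of $\mathcal E$ depends only on the prime $\mathfrak q$ of $L$ below $\fP$, and $\sum_{\fP\mid\mathfrak q}\log\Nm\fP\le[K':L]\log\Nm\mathfrak q$. As $\mathfrak q$ runs over the primes above $p$, its Frobenius element runs uniformly over a conjugacy class of $S_k$. If the elements of this class have $\omega(p)$ fixed points, then $j=1$ for a proportion $\omega(p)/k$ of the $\mathfrak q$, and each other value of $j$ occurs for a proportion at most $1/(k-1)$. Mertens' estimate for $\Q(\alpha_1)$ gives $\sum_{p\le X}\omega(p)\log p/p=\log X+O_\ell(1)$. Therefore
\[
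 \cM_{K'}(\mathcal E;X)\le\Bigl(\frac1k+\frac\ell{k-1}\Bigr)\log X+O_\ell(1)\le\frac2\ell\log X+O_\ell(1).
\]
Inserting this and~\eqref{eq:twisted} in~\eqref{eq:descent}, with $\ell$ large in terms of $n$ and $\varepsilon$, proves~\eqref{eq:main}.

For sharpness, write $\theta=m/d$. Take a totally real Galois field $K$ of degree $d$, a vector $v\in\cO_K^d$ whose entries form a $\Q$-basis of $K$, and a set $S$ of $m$ automorphisms of $K$. Let $G=G_1^d$, where $G_1$ is either $\G_m$ or the elliptic curve $y^2=t^3-t$, and let $\partial$ generate $\Lie G_1$. Put $x=\partial\otimes v$, and let $W$ be spanned by the $\partial\otimes\sigma v$ with $\sigma\in S$.

The Lie algebra of a subgroup of $G$ has the form $\partial\otimes Y$ with $Y$ defined over $\Q(i)$. In the basis $(\sigma v)_\sigma$, the space $Y$ projects injectively to some $\dim Y$ coordinates. By averaging, some translate $\tau S$ contains at most $\theta\dim Y$ of them. Conjugating by $\tau$ over $\Q(i)$ gives $\dim(W\cap(\partial\otimes Y))\le\theta\dim Y$, so $\theta(W)=\theta$.

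Now $x^{[p]}$ lies in the reduction of $W$ whenever the Frobenius element of $\fp$ is in $S$. For the elliptic curve, $x^{[p]}=0$ also holds at the supersingular primes $p\equiv3\pmod4$. By Chebotarev's theorem, the left side of~\eqref{eq:main} is at least $(\theta+o(1))\log X$ in the first case and $((1+\theta)/2+o(1))\log X$ in the second.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:subgroup}]
The largest connected subgroup of $G_\C$ with Lie algebra in $W_\C$ is stable under $\operatorname{Aut}(\C/K)$, so $H$ is defined over $K$. A homomorphism of algebraic groups commutes with $p$-th powers at almost all primes. In particular $\fh$ is stable under $p$-th powers at almost all primes. Since $\fu$ is killed by them, $\mathcal S$ is finite when $x\in\fh+\fu$.

Otherwise pass to $G/H$, whose largest unipotent subgroup is the image of $G_u$. The image of $x$ lies outside the Lie algebra of that subgroup. By the maximality of $H$,
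\[
 \theta(W/\fh)\le1-\frac1{\dim(G/H)}.
\]
Clear denominators and apply Theorem~\ref{thm:main} to $G/H$ with $u=1$. This bounds the weight of the primes outside $\mathcal S$, and subtracting from $\cM_K(1;X)\sim\log X$ gives the result.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:frobenius}]
At almost all primes of degree one, $F_\fp$ is linear and commutes with $\End_K(A)$. This proves the first assertion.

For the second, write $K=\Q(\alpha)$, where $\alpha$ is an algebraic integer with minimal polynomial $\mu$ of degree $d$. Put $v=(1,\alpha,\dots,\alpha^{d-1})$, and let $\lambda$ be the linear form on $K^d$ defined by
\[
 \lambda(1,T,\dots,T^{d-1})=\frac{\mu(T)}{T-\alpha}.
\]
Then $\lambda(v)\ne0$. Let $v^{(p)}$ be obtained by raising the entries of $v$ to the power $p$. Since $\mu(\alpha^p)\equiv0\pmod\fp$, for almost all $\fp$ we have $\lambda(v^{(p)})\not\equiv0\pmod\fp$ exactly when $\fp$ has degree one.

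A basis $e=(e_1,\dots,e_g)$ of $\Lie A$ identifies $\Hom_K(\Lie A,\Lie A^\natural)$ with $(\Lie A^\natural)^g$. Let $\tilde e\in(\Lie A^\natural)^g$ lift $e$. We apply Theorem~\ref{thm:subgroup} with
\[
 G=(A^\natural)^{gd},\qquad x=\tilde e\otimes v,\qquad W=\ker(\varphi\otimes\lambda).
\]
As $x^{[p]}=\tilde e^{[p]}\otimes v^{(p)}$, the set $\mathcal S$ consists, up to finitely many primes, of the $\fp$ of degree one with $\varphi(F_\fp)\ne0$.

Suppose that $x\in\fh+\fu$, and let $A_1$ be the image of $H$ in $A^{gd}$. Then $e\otimes v\in\Lie A_1$. By Poincar\'e reducibility, $A_1$ is the identity component of the kernel of a matrix $\psi$ with entries in $\End_K(A)$. The functor $A\mapsto\Lie A^\natural$ is additive and inverts isogenies, so the kernel of $\psi$ on $\fg$ is $\Lie A_1^\natural$. The natural map $A_1^\natural\to G$ has image in $H+G_u$. Since $(H+G_u)/H$ is a vector group and $A_1^\natural$ has no nonzero homomorphism to $\G_a$, this image lies in $H$. Hence the kernel of $\psi$ on $\fg$ lies in $\fh\subseteq W$.

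If $F:\Lie A\to\Lie A^\natural$ commutes with $\End_K(A)$, then $\psi$ kills $(Fe)\otimes v$, because it kills $e\otimes v$. So $(Fe)\otimes v\in W$, which means that $\varphi(F)=0$.

In the second case of the theorem we therefore have $x\notin\fh+\fu$. As $\fh$ contains $W\cap\fu$, which has codimension at most one in $\fu$, we have $\dim(G/H)\le g^2d+1$. Theorem~\ref{thm:subgroup} now gives
\[
 \liminf_{X\to\infty}\frac1{\log X}\sum_{\substack{\fp\in\mathcal S\\\Nm\fp\le X}}\frac{\log\Nm\fp}{\Nm\fp}\ge\frac{d}{2(g^2d+1)}\ge\frac1{2g^2+2}.
\]
The same lower bound for the Dirichlet density follows by partial summation.
\end{proof}

\end{document}
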